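\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\dist}[1]{\left\|{#1}\right\|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On Weyl's inequality in degree at least five]
{On Weyl's inequality in degree at least five: Averaging over progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
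The classical inequality of Weyl bounds the exponential sum attached to a real polynomial
of degree $k$ in terms of a rational approximation to its leading coefficient. By
Vinogradov's mean value theorem, its exponent $2^{1-k}$ may be replaced by $1/(k(k-1))$.
Here we show that it may be replaced by $(2k-1)/(k(k+1)^2)$. This exceeds both earlier
exponents for every $k\geq6$, and is asymptotically twice the second. For fifth powers we
raise Weyl's exponent from $1/16$ to $13/200$. We first average the sum over short
arithmetic progressions, varying the common difference as well as the initial term, and
reduce the estimate to a count of the pairs of progressions on which the polynomial has
nearly the same top two coefficients modulo $1$. We then carry out this count.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

The classical method of Weyl \cite{Weyl} estimates the sum
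\[
S(f)=\sum_{n=1}^N e(f(n)),\qquad e(x)=e^{2\pi i x},
\]
where $f$ is a real polynomial of degree $k\geq2$. Suppose that the leading coefficient
$\alpha$ of $f$ satisfies
\begin{equation}\label{eq approx}
\abs{\alpha-a/q}\leq q^{-2},\qquad q\geq1,\quad (a,q)=1.
\end{equation}
Then Weyl's inequality \cite[Lemma 2.4]{Vau97} states that
\begin{equation}\label{eq weyl}
S(f)\ll_{k,\eps} N^{1+\eps}\Big(\frac1q+\frac1N+\frac{q}{N^k}\Big)^{\sigma}
\end{equation}
with $\sigma=2^{1-k}$. For large $k$, Vinogradov used his mean value theorem to obtain an
exponent of order $1/(k^2\log k)$. Wooley \cite{Woo12} removed the logarithm. The sharp
form of the mean value theorem was then proved by Wooley \cite{Woo16} in degree $3$ and by
Bourgain, Demeter and Guth \cite{BDG} in higher degree (see also \cite{Woo19}). It gives
\eqref{eq weyl} with $\sigma=1/(k(k-1))$; see Bourgain \cite{Bou}. Much more is expected.

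\begin{conjecture}[{Montgomery \cite[Chapter 3]{Mon}}]\label{conj}
If \eqref{eq approx} holds then
\[
S(f)\ll_{k,\eps} N^{1+\eps}\Big(\frac1q+\frac{q}{N^k}\Big)^{1/k}.
\]
\end{conjecture}

The exponent in the mean value theorem is best possible, so any further progress towards
this conjecture has to come from another source. To our knowledge,
\begin{equation}\label{eq known}
\sigma=\max\Big(\frac1{2^{k-1}},\frac1{k(k-1)}\Big)
\end{equation}
remains the best exponent in the literature for \eqref{eq weyl}, even when
$f(x)=\alpha x^k$. For recent accounts see Hu \cite{Hu} and \cite[Section 9]{CKOSW}. In this
paper we show that \eqref{eq known} can be increased for every $k\geq6$, and for $k=5$ when
$f$ is a monomial.

Improvements have previously been obtained under further hypotheses on $\alpha$. For
$f(x)=\alpha x^k$ with $k\geq6$, Heath-Brown \cite{HB88} obtained the exponent
$\frac83\cdot2^{-k}$ in the range $N^3\leq q\leq N^{k-3}$. Robert and Sargos \cite{RS} and
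Parsell \cite{Par} proved results of the same kind for $k\geq8$. When $\alpha$ is a quadratic
irrational, Heath-Brown improved on Weyl's bound for $k=4$ \cite{HBq} and, assuming the
$abc$ conjecture, for $k=3$ \cite{HB10}.

Our main result (Theorem~\ref{thm main}) is that \eqref{eq weyl} holds for all $f$ and all
$q$ satisfying \eqref{eq approx} with
\[
\sigma=\frac{2k-1}{k(k+1)^2}\sim\frac2{k^2}.
\]
For $5\leq k\leq8$ we obtain larger exponents if $N^2\leq q\leq N^{k-2}$
(Theorem~\ref{thm middle}), or if $f$ is a monomial (Theorem~\ref{thm monomial}). The
following table gives the values of $1/\sigma$, rounded up.
\[
\begin{array}{l|ccccccc}
k&5&6&7&8&9&10&20\\ \hline
\text{The exponent \eqref{eq known}}&16&30&42&56&72&90&380\\
\text{All $f$, all $q$}&&26.8&34.5&43.2&53.0&63.7&226.2\\
\text{All $f$, $N^2\leq q\leq N^{k-2}$}&14.8&23.6&32.7&42.7&&&\\
\text{$f(x)=\alpha x^k$, all $q$}&15.4&24&32.7&42.7&&&
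\end{array}
\]
In particular we obtain a new bound in every degree $k\geq5$ when $\alpha$ is an algebraic
irrational (Corollary~\ref{cor algebraic}). Conjecture~\ref{conj} itself remains open.

To explain the approach, recall how the exponent $1/(k(k-1))$ arises. If $S(f)$ is large,
then so are the sums attached to the translates $f(n+z)$. This gives about $N$ large sums
with well separated coefficients, and the mean value theorem limits the number of such
sums. This limit depends on the ratio of the sums to their length, but hardly at all on
the length itself. We may therefore pass to much shorter sums at no cost. We use the
polynomials
\[
z\mapsto f(n+yz),\qquad \abs{n}\leq N,\quad y\leq Y,\quad z\leq Z,\quad YZ=N,
\]
with $Z$ about $N^{3/(k+1)}$. There are nearly $N^2$ of these when $k$ is large.

The difficulty is to show that their coefficients are separated. The leading coefficient is
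$\alpha y^k$, and it is only seen to precision $Z^{-k}$. Since $Y$ is much larger than $Z$,
the hypothesis \eqref{eq approx} says little about how often $\alpha y^k$ and $\alpha y'^k$
agree to this precision. We do not attempt to count such pairs $y,y'$. Instead we combine
the top two coefficients and eliminate $\alpha y'^{k-1}$ (Lemma~\ref{lem eliminate}). This
shows that a given pair contributes few coincidences unless $\alpha y^{k-1}$ has an unusually
good rational approximation. We then build $y$ one small prime at a time, in such a way
that every good approximation to $\alpha y^{k-1}$ comes from a much better approximation to
$\alpha$ (Proposition~\ref{prop multipliers}).

Several of the tools have a long history. Shifts by a product $yz$ were used by Vinogradov
and Korobov, with $n$ held fixed; see \cite[Section 8.5]{IK}, and see \cite{Bom,Woo95b} for
other refinements of the passage from mean values to Weyl sums. Treating the pair $(n,y)$ as
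one parameter and counting coincidences is the plan of Burgess's method for character sums
\cite{Bur}, which Heath-Brown and Pierce \cite{HBP} combined with the mean value theorem to
estimate mixed sums. Our averaging principle is a form of the one in \cite{HB17}. Removing a
factor $p^j$ from a rational approximation by coprimality is familiar from the work of
Vaughan \cite{Vau89} and Wooley \cite{Woo95a} on smooth Weyl sums. In low degree we apply
Weyl differencing before the mean value estimate, as in \cite{HB88,RS}.

The paper has two parts. The first reduces the estimation of $S(f)$ to a counting problem.
Section~\ref{sec principle} contains the averaging principle, and in
Section~\ref{sec reduction} we apply it to progressions (Proposition~\ref{prop reduction}).
The second part solves the counting problem. The results are stated in
Section~\ref{sec results}. In Section~\ref{sec ingredients} we attach a height to $\alpha$
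and construct the multipliers $y$. The main count is in Section~\ref{sec large}, and
coefficients of small height are treated in Section~\ref{sec small}. The short
Section~\ref{sec proof} combines the two counts. The final section, Section~\ref{sec low},
treats the degrees $5$ to $8$ and algebraic coefficients.

Throughout, $\dist{x}$ is the distance from $x$ to $\Z$, and $\eps$ is an arbitrarily small
positive number whose value may change from line to line. Unless otherwise stated, implied
constants depend only on the degree and on $\eps$. The results are trivial for bounded $N$,
so we assume that the integer $N$ is large in terms of these.

\section*{\it{Part I. Analytic Theory: The Reduction to a Counting Problem}}

\section{An averaging principle}\label{sec principle}

Let $d\geq2$ and $Z\geq1$ be integers and set $K=d(d+1)/2$. For $\beta\in\R^d$ let
\[
F(\beta)=\sum_{z=1}^Z e(\beta_1z+\dots+\beta_dz^d),\qquad
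T(\beta)=\max_I\Big|\sum_{z\in I}e(\beta_1z+\dots+\beta_dz^d)\Big|,
\]
where $I$ runs over the subintervals of $[1,Z]$. We use the mean value theorem at its
critical exponent.

\begin{theorem}[Wooley \cite{Woo16}; Bourgain, Demeter, Guth \cite{BDG}]\label{thm vmvt}
We have
\[
\int_{[0,1]^d}\abs{F(\beta)}^{2K}\,d\beta\ll Z^{K+\eps}.
\]
\end{theorem}

We say that $\beta$ and $\beta'$ are \emph{close} if
\[
\dist{\beta_d-\beta'_d}\leq Z^{-d}\qquad\text{and}\qquad
\dist{\beta_{d-1}-\beta'_{d-1}}\leq Z^{1-d}.
\]

\begin{lemma}\label{lem principle}
Let $\Omega$ be a finite non-empty set and let $\beta(\omega)\in\R^d$ for $\omega\in\Omega$.
Let $\cC$ be the number of pairs $(\omega,\omega')\in\Omega^2$ such that $\beta(\omega)$ and
$\beta(\omega')$ are close. Then
\[
\frac1{\abs{\Omega}}\sum_{\omega\in\Omega}T(\beta(\omega))\ll
Z^{1+\eps}\Big(\frac{\cC}{\abs{\Omega}^2}\Big)^{1/(2K)}.
\]
\end{lemma}

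\begin{proof}
By orthogonality,
\[
\sum_{z\in I}e(\beta_1z+\dots+\beta_dz^d)
=\int_0^1F(\beta_1+\theta,\beta_2,\dots,\beta_d)\sum_{w\in I}e(-\theta w)\,d\theta.
\]
The sum over $w$ is bounded by $\min(Z,\dist{\theta}^{-1})$, which is independent of $I$ and
has integral $O(\log 2Z)$. Minkowski's inequality and Theorem~\ref{thm vmvt} therefore give
$\int_{[0,1]^d}T^{2K}\ll Z^{K+\eps}$.

Partition $[0,1)^d$ into $Z^K$ boxes $B$ with sides $Z^{-1},\dots,Z^{-d}$, and let $T_B$ be
the supremum of $T$ on $B$. If $\beta,\beta'\in B$ then $\sum_j(\beta_j-\beta_j')z^j$ has total
variation at most $d$ on $[0,Z]$, so $T(\beta)\ll T(\beta')$ by partial summation.
Consequently,
\begin{equation}\label{eq boxes}
\sum_BT_B^{2K}\ll Z^K\int_{[0,1]^d}T(\beta)^{2K}\,d\beta\ll Z^{2K+\eps}.
\end{equation}
Let $\nu_B$ be the number of $\omega$ with $\beta(\omega)\in B+\Z^d$. Then
$\sum_B\nu_B=\abs{\Omega}$. Two points of one box are close, so $\sum_B\nu_B^2\leq\cC$. By
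H\"older's inequality,
\[
\sum_{\omega}T(\beta(\omega))\leq\sum_B\nu_BT_B\leq
\Big(\sum_B\nu_B\Big)^{1-1/K}\Big(\sum_B\nu_B^2\Big)^{1/(2K)}
\Big(\sum_BT_B^{2K}\Big)^{1/(2K)}.
\]
The lemma now follows from \eqref{eq boxes}.
\end{proof}

\section{The reduction of the sum \texorpdfstring{$S(f)$}{S(f)}}\label{sec reduction}

Let $f$ have degree $k$ and leading coefficient $\alpha$. Fix $r\in\{0,1,2\}$ such that
$d=k-r\geq3$. The integer $r$ is the number of preliminary differencing steps. Only $r=0$ is
needed for Theorem~\ref{thm main}. Set
\[
Z=\lfloor N^{3/(d+1)}\rfloor,\qquad Y=N/Z.
\]
We shall often use the relations
\begin{equation}\label{eq sizes}
YZ=N,\qquad Y\asymp N^{(d-2)/(d+1)},\qquad N^{1/4}\leq Y\leq N,\qquad Z^d\asymp N^2Y.
\end{equation}

\subsection{First steps}
Let $\cD$ be the set of $\bh=(h_1,\dots,h_r)\in\Z^r$ with $0<\abs{h_i}<N$ for all $i$, so that
$\abs{\cD}\asymp N^r$. For $\bh\in\cD$ let $f_\bh$ be obtained from $f$ by applying the $r$
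operators $g(x)\mapsto g(x+h_i)-g(x)$. It has degree $d$ and leading coefficient
$\alpha m(\bh)$, where
\[
m(\bh)=\frac{k!}{d!}\,h_1\cdots h_r,\qquad 0<\abs{m(\bh)}\leq k^2N^r.
\]
Weyl differencing \cite[Lemma 2.3]{Vau97} gives intervals $I_\bh\subseteq[1,N]$ such that
\begin{equation}\label{eq differencing}
\abs{S(f)}^{2^r}\ll N^{2^r-1}+N^{2^r-r-1}\sum_{\bh\in\cD}\abs{S_\bh},\qquad
S_\bh=\sum_{x\in I_\bh}e(f_\bh(x)).
\end{equation}
The first term accounts for the tuples in which some $h_i$ is zero. When $r=0$ the set $\cD$
consists of the empty tuple, $m(\bh)=1$, $S_\bh=S(f)$, and \eqref{eq differencing} is trivial.

\subsection{The passage to progressions}
Let $\cY$ be a non-empty set of integers in $[1,Y]$ and let
\[
\Omega=\{(\bh,y,n):\bh\in\cD,\ y\in\cY,\ n\in\Z,\ \abs{n}\leq N\}.
\]
For $\omega=(\bh,y,n)\in\Omega$ define $\beta(\omega)\in\R^d$ by
\[
f_\bh(n+yz)=f_\bh(n)+\beta_1(\omega)z+\dots+\beta_d(\omega)z^d.
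\]
Put $\gamma=\alpha m(\bh)y^{d-1}$. Then $\beta_d(\omega)=y\gamma$ and
$\beta_{d-1}(\omega)=dn\gamma+c$, where $c$ depends on $\bh$ and $y$ but not on $n$. We write
$\gamma'$ and $c'$ for the quantities attached to $\omega'=(\bh',y',n')$. Thus
$\beta(\omega)$ and $\beta(\omega')$ are close exactly when
\begin{align}
\dist{y\gamma-y'\gamma'}&\leq Z^{-d},\label{eq close1}\\
\dist{d(n\gamma-n'\gamma')+c-c'}&\leq Z^{1-d}.\label{eq close2}
\end{align}
Let $\cC(\cY)$ be the number of pairs in $\Omega^2$ that satisfy both conditions, and let
\[
\Pi(\cY)=\cC(\cY)/\abs{\Omega}^2
\]
be their proportion.

\begin{proposition}\label{prop reduction}
For every such set $\cY$ we have
\[
S(f)\ll N^{1+\eps}\,\Pi(\cY)^{1/(2^rd(d+1))}.
\]
\end{proposition}

\begin{proof}
Fix $\bh\in\cD$ and $y\in\cY$. If $x\in I_\bh$ and $1\leq z\leq Z$ then $n=x-yz$ satisfies
$\abs{n}\leq N$. Hence
\[
ZS_\bh=\sum_{\abs{n}\leq N}\ \sum_{\substack{1\leq z\leq Z\\ n+yz\in I_\bh}}e(f_\bh(n+yz)).
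\]
The inner sum is over an interval, so its absolute value is at most $T(\beta(\bh,y,n))$. We
average over $y$, sum over $\bh$ and apply Lemma~\ref{lem principle}. Since
$\abs{\Omega}\asymp N^{r+1}\abs{\cY}$, this gives
\[
\sum_{\bh\in\cD}\abs{S_\bh}\leq\frac1{Z\abs{\cY}}\sum_{\omega\in\Omega}T(\beta(\omega))
\ll N^{r+1+\eps}\,\Pi(\cY)^{1/(d(d+1))}.
\]
Substitute this into \eqref{eq differencing}. The first term there may be absorbed in the
second, because $\Pi(\cY)\geq1/\abs{\Omega}\gg N^{-4}$ and $d(d+1)\geq12$.
\end{proof}

\section*{\it{Part II. Diophantine Theory: The Count of Close Pairs}}

\section{Notation and main results}\label{sec results}

In Part II, $f$ is a real polynomial of degree $k$ with leading coefficient $\alpha$, and
$r$, $d$, $Y$, $Z$ are as in Section~\ref{sec reduction}. In the next three theorems $a/q$ is
any fraction satisfying \eqref{eq approx}, and the implied constants are independent of
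the coefficients of $f$.

\begin{theorem}[Weyl's inequality with a larger exponent]\label{thm main}
Let $k\geq3$. Then
\[
S(f)\ll N^{1+\eps}\Big(\frac1q+\frac1N+\frac q{N^k}\Big)^{\sigma_k},\qquad\text{where}\qquad
\sigma_k=\frac{2k-1}{k(k+1)^2}.
\]
\end{theorem}

The inequality $\sigma_k>1/(k(k-1))$ is equivalent to $k^2>5k$. Since $k(k-1)<2^{k-1}$ for
$k\geq6$, the exponent $\sigma_k$ exceeds \eqref{eq known} for all $k\geq6$. In low degree we
can do better. Let
\[
\tau_5=\frac{13}{192},\qquad\tau_6=\frac{17}{400},\qquad\tau_7=\frac3{98},\qquad
\tau_8=\frac3{128},\qquad\tau_k=\sigma_k\quad(k\geq9).
\]

\begin{theorem}\label{thm middle}
Let $k\geq5$ and suppose that $N^2\leq q\leq N^{k-2}$. Then $S(f)\ll N^{1-\tau_k+\eps}$.
\end{theorem}

\begin{theorem}\label{thm monomial}
Let $\rho_5=13/200$ and let $\rho_k=3/(2k^2)$ for $k=6,7,8$. Then for $5\leq k\leq8$,
\[
\sum_{n=1}^Ne(\alpha n^k)\ll N^{1+\eps}\Big(\frac1q+\frac1N+\frac q{N^k}\Big)^{\rho_k}.
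\]
\end{theorem}

\begin{corollary}\label{cor algebraic}
Let $k\geq5$ and suppose that $\alpha$ is an algebraic irrational. Then
$S(f)\ll N^{1-\tau_k+\eps}$, and for every interval $J\subseteq[0,1)$ we have
\[
\#\{1\leq n\leq N:f(n)\in J+\Z\}=\abs{J}N+O(N^{1-\tau_k+\eps}).
\]
The implied constants depend only on $\alpha$, $k$ and $\eps$.
\end{corollary}

\section{Ingredients needed for the count}\label{sec ingredients}

\subsection{The height of the leading coefficient}
It is convenient to replace $q$ by a quantity that depends only on $\alpha$, $k$ and $N$.
Define the \emph{height}
\[
H=\min_{v\geq1}\big(v+N^k\dist{v\alpha}\big),
\]
where $v$ runs over the positive integers. If $v$ attains the minimum and $b$ is an integer
nearest to $v\alpha$, then $(b,v)=1$, since dividing by a common factor would lower the
minimum. We may therefore write
\begin{equation}\label{eq height}
\alpha=\frac bv+\theta,\qquad(b,v)=1,\qquad\abs{\theta}\leq\frac12,\qquad
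H=v(1+N^k\abs{\theta}).
\end{equation}
We also record that \eqref{eq approx} implies
\begin{equation}\label{eq gap}
\dist{u\alpha}\geq\frac1q-\frac{\abs{u}}{q^2}\geq\frac1{2q},\qquad
u\in\Z,\quad0<\abs{u}\leq q/2.
\end{equation}

\begin{lemma}\label{lem height}
The height has the following properties.
\begin{enumerate}
\item\label{part all} Every fraction satisfying \eqref{eq approx} has
$H\geq\frac12\min(q,N^k/q)$.
\item\label{part some} Some fraction satisfying \eqref{eq approx} has $H/2\leq q\leq2N^k/H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \eqref{part all} follows from \eqref{eq gap} on considering the cases $v>q/2$ and
$v\leq q/2$. For part \eqref{part some} let $Q=2N^k/H$. Then $Q\geq1$, because
$H\leq1+N^k/2$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\leq Q$ and
$\abs{q\alpha-a}\leq1/Q$. It satisfies \eqref{eq approx}, and $H\leq q+N^k/Q=q+H/2$.
\end{proof}

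\subsection{Multiplication by a power of one prime}
Let $t$ be a positive integer, let $P=Y^{1/t}$, and let $\cP$ be the set of primes in
$(P/2,P]$. In the rest of this section, implied constants and the lower bound on $N$ may
depend on $t$. The next lemma says that for most $p\in\cP$, multiplication by $p^j$ creates
no new good approximations.

\begin{lemma}\label{lem one prime}
Let $j$ be a positive integer and let $V,\lambda>0$ satisfy $2VP^j\lambda<1$. To each
$\xi\in\R$ one can attach a positive integer $w(\xi)\leq\max(1,VP^j)$ with the following
property. If $p\in\cP$ does not divide $w(\xi)$, and $u$ is an integer with
$0<\abs{u}\leq V$ and $\dist{u\xi p^j}\leq\lambda$, then
\[
\dist{u\xi}\leq p^{-j}\dist{u\xi p^j}.
\]
\end{lemma}

\begin{proof}
Consider the pairs of integers $(x,s)$ with $0<\abs{x}\leq VP^j$ and
$\abs{x\xi-s}\leq\lambda$. If there are none, take $w(\xi)=1$; the assertion is then vacuous.
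Any two such pairs satisfy
\[
\abs{xs'-x's}=\abs{x(s'-x'\xi)-x'(s-x\xi)}\leq2VP^j\lambda<1.
\]
Hence the fraction $s/x$ is the same for all of them. Let $w(\xi)$ be its denominator in
lowest terms.

Now let $u$ and $p$ be as in the statement and let $s$ be an integer nearest to $u\xi p^j$.
Then $(up^j,s)$ is one of the pairs above. The reduced denominator of $s/(up^j)$ is thus
prime to $p$, so $p^j$ divides $s$. It follows that
$\dist{u\xi}\leq\abs{u\xi-s/p^j}=p^{-j}\dist{u\xi p^j}$.
\end{proof}

\subsection{The construction of the multipliers}
We now apply the lemma $t$ times.

\begin{proposition}\label{prop multipliers}
Suppose that \eqref{eq approx} holds. Let two triples $(j,U,\eta)$ be given, each with $j$ an
integer, $1\leq j\leq k$, $1\leq U\leq N^5$ and $\eta>0$. There is a set $\cY$ of integers in
$[2^{-t}Y,Y]$, with $\abs{\cY}\gg Y(\log N)^{-t}$, such that
\[
\#\{u\in\Z:\abs{u}\leq U,\ \dist{u\alpha y^j+\mu}\leq\eta\}\ll
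P^k\Big(1+U\eta+\frac Uq+\frac{q\eta}{Y^j}\Big)
\]
for both triples, all $y\in\cY$ and all $\mu\in\R$.
\end{proposition}

\begin{proof}
For each of the two triples set
\[
V=\min(U,q/2),\qquad\lambda=\frac14\min\Big(\frac1{VP^j},\frac{(2^{-t}Y)^j}{q}\Big),
\]
and let $w$ be the function given by Lemma~\ref{lem one prime}. We choose
$p_1,\dots,p_t\in\cP$ in succession. Writing $\xi_0=\alpha$ and
$\xi_i=\alpha(p_1\cdots p_i)^j$, we require that
\[
p_i\nmid w(\xi_{i-1})
\]
for both triples. Since $w(\xi_{i-1})\leq N^{k+5}$ and $P\geq N^{1/(4t)}$, this excludes
$O(1)$ primes once $p_1,\dots,p_{i-1}$ have been chosen. Thus there are $\gg(P/\log N)^t$
admissible sequences. Let $\cY$ be the set of their products. Each product arises at most
$t!$ times, so $\cY$ has the stated size.

Fix one of the triples and let $y=p_1\cdots p_t\in\cY$. We claim that
\begin{equation}\label{eq separated}
\dist{u\alpha y^j}>\lambda,\qquad u\in\Z,\quad0<\abs{u}\leq V.
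\end{equation}
Suppose instead that $\dist{u\xi_t}\leq\lambda$. Applying Lemma~\ref{lem one prime} for
$i=t,t-1,\dots,1$ in turn, we find that
$\dist{u\xi_{i-1}}\leq p_i^{-j}\dist{u\xi_i}\leq\lambda$. Therefore
$\dist{u\alpha}\leq\lambda y^{-j}\leq1/(4q)$. This contradicts \eqref{eq gap} and proves the
claim.

Each integer $u$ to be counted gives a point $(u,u\alpha y^j+\mu-s)$ of the rectangle
$[-U,U]\times[-\eta,\eta]$, for some $s\in\Z$. By \eqref{eq separated}, a rectangle with sides
$V$ and $\lambda$ contains such a point for at most one $u$. The count is therefore
\[
\ll\frac UV\Big(1+\frac\eta\lambda\Big)\ll\frac UV\Big(1+\eta VP^j+\frac{q\eta}{Y^j}\Big)
\ll U\eta P^j+\Big(1+\frac Uq\Big)\Big(1+\frac{q\eta}{Y^j}\Big).
\]
On multiplying out we obtain the proposition.
\end{proof}

\section{The count for coefficients of large height}\label{sec large}

In this section we prove the following estimate.

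\begin{proposition}\label{prop large}
For every $\eps>0$ there is a non-empty set $\cY$ of integers in $[1,Y]$ such that
\[
\Pi(\cY)\ll\frac{N^\eps}{N^{r+1}Y}\Big(1+\frac{NY}H\Big)\Big(1+\frac{N^r}H\Big).
\]
\end{proposition}

When $H\geq\max(NY,N^r)$ this is sharp up to the factor $N^\eps$, as the diagonal pairs
$\omega=\omega'$ show.

\subsection{An elimination}
For $\bh\in\cD$ and an integer $y\in[1,Y]$, let $W(\bh,y)$ be the number of integers $\Delta$
such that
\begin{equation}\label{eq W}
\abs{\Delta}\leq4NY,\qquad\dist{d\Delta\gamma}\leq4dNZ^{-d},
\end{equation}
where $\gamma=\alpha m(\bh)y^{d-1}$ as before.

\begin{lemma}\label{lem eliminate}
Let $\bh,\bh'\in\cD$ and let $y,y'\in[1,Y]$ be integers, and suppose that \eqref{eq close1}
holds. The number of pairs of integers $n,n'\in[-N,N]$ that satisfy \eqref{eq close2} is at
most
\[
\frac{5N\gcd(y,y')}{y}\,W(\bh,y).
\]
\end{lemma}

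\begin{proof}
We may suppose that there is such a pair. Any other differs from it by a pair of integers
$(u,u')$ with
\[
\abs{u},\abs{u'}\leq2N,\qquad\dist{d(u\gamma-u'\gamma')}\leq2Z^{1-d}.
\]
Let $\Delta=uy'-u'y$, so that $\abs{\Delta}\leq4NY$. We have the identity
\[
\Delta\gamma=y'(u\gamma-u'\gamma')-u'(y\gamma-y'\gamma').
\]
Multiplying by $d$ and using \eqref{eq close1} and $YZ=N$, we obtain
\[
\dist{d\Delta\gamma}\leq2YZ^{1-d}+2dNZ^{-d}\leq4dNZ^{-d}.
\]
Thus $\Delta$ satisfies \eqref{eq W}. Let $g=\gcd(y,y')$. The value of $\Delta$ determines $u$
modulo $y/g$, and $\Delta$ and $u$ together determine $u'$. Each $\Delta$ therefore arises from
at most $1+4Ng/y\leq5Ng/y$ pairs.
\end{proof}

\subsection{The choice of the set \texorpdfstring{$\cY$}{Y}}
Take $a/q$ as in part \eqref{part some} of Lemma~\ref{lem height}, so that
\begin{equation}\label{eq qH}
\frac1q+\frac q{N^k}\leq\frac4H.
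\end{equation}
Let $t=\lceil k/\eps\rceil$, so that $P^k\leq N^\eps$. Let $\cY$ be the set that
Proposition~\ref{prop multipliers} attaches to the triples
\[
\big(d-1,\ 4k^3N^{r+1}Y,\ 4dNZ^{-d}\big)\qquad\text{and}\qquad\big(d,\ k^2N^r,\ Z^{-d}\big).
\]

\begin{lemma}\label{lem W}
For every $y\in\cY$ we have
\[
\sum_{\bh\in\cD}W(\bh,y)\ll N^{r+\eps}\Big(1+\frac{NY}H\Big).
\]
\end{lemma}

\begin{proof}
Let $(j,U,\eta)$ be the first triple. The pairs $(\bh,\Delta)$ with $\Delta=0$ contribute
$O(N^r)$. For the others, $u=d\,m(\bh)\Delta$ is a non-zero integer with $\abs{u}\leq U$ and
$\dist{u\alpha y^{d-1}}\leq\eta$. By the divisor bound, each $u$ comes from $O(N^\eps)$ pairs.
By \eqref{eq sizes} and $k=d+r$ we have
\[
U\eta\ll\frac{N^{r+2}Y}{Z^d}\ll N^r,\qquad\frac Uq\ll N^{r+1}Y\cdot\frac1q,\qquad
\frac{q\eta}{Y^{d-1}}\ll\frac{qNY}{N^d}=N^{r+1}Y\cdot\frac q{N^k}.
\]
The lemma follows from Proposition~\ref{prop multipliers} and \eqref{eq qH}.
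\end{proof}

\begin{lemma}\label{lem h}
Given $\bh\in\cD$ and $y,y'\in\cY$, the number of $\bh'\in\cD$ for which \eqref{eq close1}
holds is $\ll N^\eps(1+N^r/H)$.
\end{lemma}

\begin{proof}
Let $(j,U,\eta)$ be the second triple. The integer $u=m(\bh')$ satisfies $\abs{u}\leq U$ and
$\dist{u\alpha y'^d-y\gamma}\leq\eta$, and each $u$ comes from $O(N^\eps)$ tuples $\bh'$. Since
$r\leq2$, we have
\[
U\eta\ll\frac{N^r}{N^2Y}\ll1,\qquad\frac Uq\ll N^r\cdot\frac1q,\qquad
\frac{q\eta}{Y^d}=N^r\cdot\frac q{N^k}.
\]
We again conclude by Proposition~\ref{prop multipliers} and \eqref{eq qH}.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop large}}
We count the close pairs by choosing $y$, $y'$ and $\bh$, then $\bh'$, and finally $n$ and
$n'$. For $y\in\cY$ we have $N/y\ll Z$. Hence Lemmas~\ref{lem eliminate}, \ref{lem h} and
\ref{lem W} give
\begin{align*}
\cC(\cY)&\ll N^\eps Z\Big(1+\frac{N^r}H\Big)\sum_{y,y'\in\cY}\gcd(y,y')\sum_{\bh\in\cD}W(\bh,y)\\
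&\ll N^{r+\eps}Z\Big(1+\frac{N^r}H\Big)\Big(1+\frac{NY}H\Big)\sum_{y,y'\leq Y}\gcd(y,y').
\end{align*}
The last sum is at most $\sum_{g\leq Y}g(Y/g)^2\ll Y^2\log N$, and $ZY^2=NY$. It remains to
divide by $\abs{\Omega}^2$, where $\abs{\Omega}\gg N^{r+1}Y(\log N)^{-t}$. \qed

\section{The count for coefficients of small height}\label{sec small}

In this section $r=0$, so $d=k$. When the height is small, the conditions \eqref{eq close1}
and \eqref{eq close2} force congruences, and we can count directly.

\begin{proposition}\label{prop small}
Suppose that $r=0$ and $H\leq NY$. There is a non-empty set $\cY$ of integers in $[1,Y]$ such
that
\[
\Pi(\cY)\ll N^\eps\Big(\frac1Y+\frac1H\Big)\Big(\frac1N+\frac1H\Big).
\]
\end{proposition}

Write $\alpha=b/v+\theta$ as in \eqref{eq height}, so that $v\leq H\leq N^2$ and
$v\abs{\theta}\leq HN^{-k}$. Let $\cY$ be the set of primes in $(Y/2,Y]$ that do not divide $v$.
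Only $O(1)$ primes in this interval divide $v$, so $\abs{\cY}\gg Y/\log N$. We use the following
observation twice.

\begin{lemma}\label{lem congruence}
Let $u\in\Z$ and $\eta>0$ satisfy $\dist{u\alpha}\leq\eta$ and $v(\abs{u\theta}+\eta)<1$. Then
$v\mid u$ and $\abs{u\theta}\leq\eta$.
\end{lemma}

\begin{proof}
Let $s$ be an integer nearest to $u\alpha$. Then $\abs{ub/v-s}\leq\abs{u\theta}+\eta<1/v$, so
$ub/v=s$. Hence $v\mid u$ and $u\theta=u\alpha-s$.
\end{proof}

\subsection{The top coefficient}
\begin{lemma}\label{lem top}
Given $y\in\cY$, the number of $y'\in\cY$ satisfying \eqref{eq close1} is
$\ll N^\eps(1+Y/H)$.
\end{lemma}

\begin{proof}
Take $u=y^k-y'^k$ and $\eta=Z^{-k}$, so that $\dist{u\alpha}\leq\eta$. By \eqref{eq sizes},
\[
v(\abs{u\theta}+\eta)\leq HN^{-k}Y^k+HZ^{-k}=2HZ^{-k}\ll1/N.
\]
Lemma~\ref{lem congruence} gives $y'^k\equiv y^k\pmod v$ and
$\abs{\theta}\abs{y-y'}Y^{k-1}\ll Z^{-k}$. The latter bound and the trivial bound
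$\abs{y-y'}\leq Y$ together give
\[
\abs{y-y'}\ll\frac Y{1+N^k\abs{\theta}}=\frac{Yv}H.
\]
Since $y$ is prime to $v$, the congruence confines $y'$ to $O(v^\eps)$ classes modulo $v$. Each
class has $O(1+Y/H)$ elements in the interval just found.
\end{proof}

\subsection{The second coefficient}
\begin{lemma}\label{lem second}
Given $y,y'\in\cY$ and $n'$, the number of integers $n\in[-N,N]$ satisfying \eqref{eq close2}
is $\ll1+N/H$.
\end{lemma}

\begin{proof}
Let $n_1$ and $n_2$ be two solutions. Take $u=ky^{k-1}(n_1-n_2)$ and $\eta=2Z^{1-k}$, so that
$\dist{u\alpha}\leq\eta$. By \eqref{eq sizes},
\[
v(\abs{u\theta}+\eta)\ll HN^{1-k}Y^{k-1}+HZ^{1-k}=2HZ^{1-k}\ll Z/N=1/Y.
\]
So Lemma~\ref{lem congruence} applies. Since $y$ is prime to $v$, it gives $v\mid k(n_1-n_2)$.
It also gives $\abs{\theta}\abs{n_1-n_2}\ll N^{1-k}$. As $\abs{n_1-n_2}\leq2N$, we conclude that
\[
\abs{n_1-n_2}\ll\frac N{1+N^k\abs{\theta}}=\frac{Nv}H.
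\]
Distinct solutions are at least $v/k$ apart, and the lemma follows.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop small}}
There are $O(NY)$ choices of $y$ and $n'$. By Lemmas~\ref{lem top} and \ref{lem second},
\[
\cC(\cY)\ll N^{1+\eps}Y\Big(1+\frac YH\Big)\Big(1+\frac NH\Big).
\]
Since $\abs{\Omega}\gg NY/\log N$, the proposition follows. \qed

\section{The combination of the two counts: Proof of Theorem~\ref{thm main}}\label{sec proof}

Take $r=0$. We use Proposition~\ref{prop large} if $H>NY$ and Proposition~\ref{prop small} if
$H\leq NY$. In both cases we obtain a set $\cY$ with
\[
\Pi(\cY)\ll N^\eps\Big(\frac1Y+\frac1H\Big)\Big(\frac1N+\frac1H\Big).
\]
Let $\kappa=(k-2)/(k+1)$. Since $Y\asymp N^\kappa$, $0<\kappa<1$ and $H\geq1$, we have
$1/Y+1/H\ll(1/N+1/H)^\kappa$. Proposition~\ref{prop reduction} now gives
\[
S(f)\ll N^{1+\eps}\Big(\frac1N+\frac1H\Big)^{(1+\kappa)/(k(k+1))}.
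\]
The exponent is $\sigma_k$. Finally, part \eqref{part all} of Lemma~\ref{lem height} shows that
$1/H\ll1/q+q/N^k$ for every fraction satisfying \eqref{eq approx}. \qed

\begin{remark}
For $r=0$ we always have $\Pi(\cY)\geq1/\abs{\Omega}\gg N^{-2}$. So no choice of $Z$ and $\cY$
in this argument can give an exponent larger than $2/(k(k+1))$. We also note that the
exponent $1/(k(k-1))$ is known when the approximation is to any coefficient of degree at
least $2$, whereas Theorem~\ref{thm main} concerns only the leading coefficient.
\end{remark}

\section{The estimates in low degree and for algebraic coefficients}\label{sec low}

Propositions~\ref{prop reduction} and \ref{prop large} show that, for $r\in\{0,1,2\}$ and
$d=k-r\geq3$,
\begin{equation}\label{eq general}
S(f)\ll N^{1+\eps}\left(\frac{(1+NY/H)(1+N^r/H)}{N^{r+2-3/(d+1)}}\right)^{1/(2^rd(d+1))}.
\end{equation}
If $H\gg\max(NY,N^r)$, this reads
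\begin{equation}\label{eq saving}
S(f)\ll N^{1-\tau(k,r)+\eps},\qquad\tau(k,r)=\frac{r+2-3/(d+1)}{2^rd(d+1)}.
\end{equation}
We have
\[
\tau(k,0)=\sigma_k,\qquad\tau(k,1)=\frac3{2k^2},\qquad\tau(5,2)=\frac{13}{192},\qquad
\tau(6,2)=\frac{17}{400}.
\]

\subsection{Proof of Theorem~\ref{thm middle}}
By Lemma~\ref{lem height} we have $H\geq N^2/2$, so \eqref{eq saving} applies. We take $r=2$
for $k=5,6$, we take $r=1$ for $k=7,8$, and we take $r=0$ for $k\geq9$. \qed

\subsection{Proof of Theorem~\ref{thm monomial}}
Let $f(x)=\alpha x^k$ and $\rho=\rho_k$. By Lemma~\ref{lem height} it suffices to show that
\begin{equation}\label{eq goal}
S(f)\ll N^{1+\eps}(H^{-\rho}+N^{-\rho}).
\end{equation}
The major arc approximation for $k$th powers
\cite[Theorems 4.1 and 4.2 and Lemma 2.8]{Vau97} states that if $\alpha=b/v+\theta$ with
$(b,v)=1$ and $\abs{\theta}\leq1/2$, then
\[
S(f)\ll Nv^{-1/k}(1+N^k\abs{\theta})^{-1/k}+v^{1/2+\eps}(1+N^k\abs{\theta})^{1/2}.
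\]
By \eqref{eq height} this gives $S(f)\ll NH^{-1/k}+H^{1/2+\eps}$. Since $\rho\leq1/k$, we
obtain \eqref{eq goal} when $H\leq N^{2-2\rho}$.

Suppose now that $H>N^{2-2\rho}$. If $k=6,7,8$, take $r=1$. Then $NY\asymp N^{2-3/k}\ll H$, and
\eqref{eq saving} gives \eqref{eq goal}. If $k=5$, take $r=2$. Then $NY\asymp N^{5/4}\ll H$ and
$N^2/H\leq N^{2\rho}$, so \eqref{eq general} gives
\[
S(f)\ll N^{1-(13/4-2\rho)/48+\eps}.
\]
For $\rho=13/200$ we have $(13/4-2\rho)/48=\rho$, and \eqref{eq goal} follows. \qed

\subsection{Proof of Corollary~\ref{cor algebraic}}
Let $\ell$ be an integer with $1\leq\ell\leq N^{1/2}$. By Dirichlet's theorem there is a reduced
fraction $a/q$ with $q\leq N^{k-2}$ and $\abs{q\ell\alpha-a}\leq N^{2-k}$. Roth's theorem
\cite{Roth} gives $\dist{u\alpha}\gg_\alpha u^{-11/10}$ for all positive integers $u$. Since
$k\geq5$, it follows that $q\ell\gg_\alpha N^{30/11}$. Hence $q\geq N^2$ once $N$ is large in
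terms of $\alpha$. Theorem~\ref{thm middle} therefore applies to $\ell f$ and gives
$S(\ell f)\ll N^{1-\tau_k+\eps}$. The case $\ell=1$ is the first assertion. By the
Erd\H{o}s--Tur\'an inequality \cite[Chapter 1]{Mon}, the error in the second is
\[
\ll N^{1/2}+\sum_{\ell\leq N^{1/2}}\frac{\abs{S(\ell f)}}\ell\ll N^{1-\tau_k+\eps}.
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Bom} E.~Bombieri, \emph{On Vinogradov's mean value theorem and Weyl sums},
Automorphic forms and analytic number theory (Montreal, 1989), Univ. Montr\'eal, 1990, 7--24.

\bibitem{Bou} J.~Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math.
\textbf{296} (2017), 30--40.

\bibitem{BDG} J.~Bourgain, C.~Demeter and L.~Guth, \emph{Proof of the main conjecture in
Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2)
\textbf{184} (2016), 633--682.

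\bibitem{Bur} D.~A. Burgess, \emph{On character sums and primitive roots}, Proc. London Math.
Soc. (3) \textbf{12} (1962), 179--192.

\bibitem{CKOSW} T.~Cochrane, K.~Kydoniatis, M.~Ostergaard, C.~Spencer and K.~Wilson,
\emph{Solutions to the polynomial congruence $f_1(x_1)+\cdots+f_n(x_n)\equiv c$ mod $q$ with
restricted variables}, arXiv:2612.04109.

\bibitem{HB88} D.~R. Heath-Brown, \emph{Weyl's inequality, Hua's inequality, and Waring's
problem}, J. London Math. Soc. (2) \textbf{38} (1988), 216--230.

\bibitem{HB10} D.~R. Heath-Brown, \emph{Bounds for the cubic Weyl sum}, J. Math. Sci.
\textbf{171} (2010), 813--823.

\bibitem{HB17} D.~R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums
via Vinogradov's mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 88--103.

\bibitem{HBq} D.~R. Heath-Brown, \emph{Bounds for the quartic Weyl sum}, preprint, 2023.

\bibitem{HBP} D.~R. Heath-Brown and L.~B. Pierce, \emph{Burgess bounds for short mixed
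character sums}, J. London Math. Soc. (2) \textbf{91} (2015), 693--708.

\bibitem{Hu} X.~Hu, \emph{Improved Weyl bounds on short intervals}, arXiv:2609.02478.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc.
Colloq. Publ., vol.~53, Amer. Math. Soc., 2004.

\bibitem{Mon} H.~L. Montgomery, \emph{Ten lectures on the interface between analytic number
theory and harmonic analysis}, CBMS Regional Conf. Ser. in Math., vol.~84, Amer. Math. Soc.,
1994.

\bibitem{Par} S.~T. Parsell, \emph{A note on Weyl's inequality for eighth powers}, Rocky
Mountain J. Math. \textbf{44} (2014), 259--268.

\bibitem{RS} O.~Robert and P.~Sargos, \emph{Un th\'eor\`eme de moyenne pour les sommes
d'exponentielles. Application \`a l'in\'egalit\'e de Weyl}, Publ. Inst. Math. (Beograd)
\textbf{67} (2000), 14--30.

\bibitem{Roth} K.~F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika
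\textbf{2} (1955), 1--20.

\bibitem{Vau89} R.~C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math.
\textbf{162} (1989), 1--71.

\bibitem{Vau97} R.~C. Vaughan, \emph{The Hardy--Littlewood method}, second ed., Cambridge
Tracts in Math., vol.~125, Cambridge Univ. Press, 1997.

\bibitem{Weyl} H.~Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod. Eins}, Math. Ann.
\textbf{77} (1916), 313--352.

\bibitem{Woo95a} T.~D. Wooley, \emph{New estimates for smooth Weyl sums}, J. London Math. Soc.
(2) \textbf{51} (1995), 1--13.

\bibitem{Woo95b} T.~D. Wooley, \emph{New estimates for Weyl sums}, Quart. J. Math. Oxford (2)
\textbf{46} (1995), 119--127.

\bibitem{Woo12} T.~D. Wooley, \emph{Vinogradov's mean value theorem via efficient
congruencing}, Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

\bibitem{Woo16} T.~D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean
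value theorem}, Adv. Math. \textbf{294} (2016), 532--561.

\bibitem{Woo19} T.~D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's
mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}

\end{document}
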